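\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,mathrsfs,enumitem,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\F}{\mathscr F}
\newcommand{\cm}{\mathscr C}
\newcommand{\cl}{\mathscr C_{\mathrm{loc}}}
\newcommand{\mucr}{\mu_{\mathrm{cr}}}
\newcommand{\disc}{\mathcal B}
\newcommand{\nn}{\mathbf n}
\newcommand{\tg}{\boldsymbol\tau}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ob}{\overline\Omega}

\begin{document}

\title{Stratified solitary water waves of extreme form}
\author{Claude}
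\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two-dimensional solitary gravity waves on a stably stratified fluid of finite depth, with an arbitrary smooth current at infinity. Chen, Walsh, and Wheeler constructed a global curve of such waves along which the horizontal relative velocity comes arbitrarily close to zero. We continue this curve, allowing the streamlines to overturn, until the full relative velocity vanishes. The Froude number and amplitude stay bounded, and every sequence tending to the end of the curve has a subsequence that converges to a nontrivial solitary wave with a stagnation point on the vertical line through its crest. Either the limiting wave has a $120^\circ$ corner at the crest, or it is smooth and stagnates below the surface. Both alternatives occur.

The proof rests on a priori estimates for all monotone solitary waves without stagnation points. They require no bound on the slope and no sign condition on the vorticity.
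\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A solitary wave on homogeneous still water cannot grow indefinitely. The family of such waves ends with a highest one, whose crest is a corner of $120^\circ$ at which the fluid moves with the wave. In the ocean the density varies with depth, and waves ride on sheared currents. For an arbitrary stable density and an arbitrary current, Chen, Walsh, and Wheeler \cite{CWW} constructed a global curve of solitary waves along which $\inf(c-u)\to0$, where $c$ is the wave speed and $u$ the horizontal velocity.

That theorem leaves open whether there is a wave at the end of the curve. The speed and amplitude might be unbounded. The condition $c-u\to0$ might also mean only that some streamline is becoming vertical, with the fluid on it still in motion relative to the wave. In this paper we show, under the same hypotheses, that the curve can be continued to a wave with a true stagnation point, and we determine the shape of that wave at its crest.

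We use the dimensionless variables of \cite{CWW}, shifted so that the bed is $B=\{y=0\}$. The depth at infinity, the surface density, and the pseudo-volumetric flux all equal $1$. The only parameter is $\mu=1/F^2$, where $F$ is the Froude number. The pseudo stream function $\psi$ determines the density and the relative velocity through $\varrho=\rho(\psi)$ and $\sqrt\varrho\,(u-c,v)=(\psi_y,-\psi_x)$. The data are an exponent $\alpha\in(0,1/2]$ and functions
\begin{equation}\label{data}
\rho,U\in C^{2+\alpha}([0,1]),\qquad \rho(0)=1,\quad \rho'\ge0,\quad U>0,\quad \int_0^1\frac{dt}{U(t)}=1 .
\end{equation}
Here $U(t)$ is the value of $|\nabla\psi|$ at infinity on the streamline $\{\psi=t\}$. That streamline has asymptotic height $H(t)=\int_t^1U^{-1}$, and the laminar flow at infinity is $\mathring\psi(y)=H^{-1}(y)$. Prescribing \eqref{data} is equivalent to prescribing the stable density $\mathring\varrho$ and the profile $u^*$ in \cite[Theorem~1.1]{CWW}. We write $U_0=U(0)$.

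In a fluid domain $\Omega$ with free surface $S$, the steady Euler equations become
\begin{equation}\label{problem}
\left\{\begin{aligned}
&\Delta\psi=f(\psi,y):=UU'(\psi)-\mu\rho'(\psi)\,(y-H(\psi))&&\text{in }\Omega,\\
&\psi=0,\qquad |\nabla\psi|^2=U_0^2-2\mu(y-1)&&\text{on }S,\\
&\psi=1&&\text{on }B .
\end{aligned}\right.
\end{equation}
We extend $\psi$ by zero above $S$. The critical value of the parameter is
\begin{equation}\label{mucr}
\mucr=\min\Big\{\int_0^1U^3\phi'^2\,dt\ :\ \phi(1)=0,\quad \phi(0)^2+\int_0^1\rho'\phi^2\,dt=1\Big\},
\end{equation}
and a wave is \emph{supercritical} if $\mu<\mucr$.

By a \emph{regular wave} we mean a solution $W=(\Omega,\psi,\mu)$ of \eqref{problem}, even in $x$ and with $0<\mu<\mucr$, that has the following properties.
\begin{enumerate}[label=(R\arabic*)]
\item $\Omega$ is the region between $B$ and a simple $C^{3+\alpha}$ curve $S\subset\{y>0\}$, and $\psi\in C^{3+\alpha}_{\mathrm b}(\Ob)$ takes values in $[0,1]$.
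\item For large $|x|$ the streamlines are graphs $y=h(x,t)$. The function $h-H$ and its first two derivatives tend to zero uniformly as $|x|\to\infty$.
\item $\nabla\psi\ne0$ in $\Ob$.
\end{enumerate}
In particular, the streamlines and the surface may overhang. The surface meets $\{x=0\}$ in a single point $(0,1+a)$, the \emph{crest}. We call $a$ the \emph{amplitude} and $L=\{0\}\times[0,1+a]$ the \emph{crest line}. A wave is \emph{monotone} if $\psi_x<0$ in $\Ob\cap\{x>0,\ y>0\}$. The set of monotone regular waves is denoted by $\W$ and given the metric $\sup|\psi-\tilde\psi|+|\mu-\tilde\mu|$.

An \emph{extreme wave} is an even, monotone, supercritical solution of \eqref{problem} that has a \emph{stagnation point}, that is, a point of $\Ob$ where $\nabla\psi=0$. We require that $\psi\in C^1(\Ob)$, that (R2) hold, and that (R1) hold with its smoothness conditions imposed only away from the crest. By monotonicity, an extreme wave is never laminar.

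Finally, we say that waves $W_j$ \emph{converge} to $W$ if $\mu_j\to\mu$, $\psi_j\to\psi$ uniformly, $S_j\to S$ in the Hausdorff distance, and $S_j$ and $\psi_j$ converge in $C^3$. The last convergence is required to be uniform outside any neighborhood of the crest, and everywhere if the crest of $W$ is not a stagnation point. For $\psi_j$ it refers to smooth extensions across $S_j$.

\subsection{Statement of results}

\subsubsection*{Existence theory}

\begin{theorem}[Existence of extreme solitary waves]\label{main}
For any data \eqref{data} there is a continuous curve $\cm=\{W(s):0<s<\infty\}\subset\W$ with the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item {\rm(Critical laminar flow)} As $s\to0$, $W(s)$ converges to the laminar flow $\mathring\psi$ with $\mu=\mucr$.
\item {\rm(Bounds)} The Froude number, the amplitude, and the velocity are bounded along $\cm$.
\item {\rm(Extreme wave)} We have $\min_{\{x=0\}}|\nabla\psi(s)|\to0$ as $s\to\infty$. Every sequence $s_j\to\infty$ has a subsequence along which $W(s_j)$ converges to an extreme wave.
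\item {\rm(Limiting form)} Any such limit has $\psi\in C^{1+1/2}(\Ob)$, and all of its stagnation points lie on the crest line. Exactly one of the following holds.
\begin{enumerate}[label=\rm(\roman*)]
\item The crest is an isolated stagnation point and a corner of $120^\circ$. Near it, $S$ is a graph whose slope tends to $\mp1/\sqrt3$ as $x\to0\pm$.
\item Both $S$ and $\psi$ are of class $C^{3+\alpha}$ everywhere, and there is a stagnation point strictly below the crest, possibly on the bed.
\end{enumerate}
\end{enumerate}
\end{theorem}

One might hope that the limit always has a Stokes corner. The next result shows that this is true under an explicit condition but false in general.

\begin{theorem}[Location of the stagnation point]\label{location}\hfill
\begin{enumerate}[label=\rm(\alph*)]
\item Suppose that
\begin{equation}\label{criterion}
U^2\ge\rho\,U_0^2\ \text{ on }[0,1]\qquad\text{and}\qquad 2\mucr(\rho(1)-1)\le U_0^2 .
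\end{equation}
Then every limit in Theorem~\ref{main} is of type {\rm(i)}, and the crest is its only stagnation point.
\item There are data with constant density and constant vorticity for which every limit is of type {\rm(ii)}.
\end{enumerate}
\end{theorem}

The first condition in \eqref{criterion} says that the speed of the current relative to the wave is smallest at the surface. The second is automatic for constant density. Both hold for a fluid at rest at infinity with any stable stratification satisfying $\max\varrho/\min\varrho\le4/3$.

\begin{remark}
(i) For as long as $u<c$, our construction coincides with that of \cite{CWW}, so the curve found there is an initial part of $\cm$. Near each of its points, $\cm$ has a real-analytic parametrization in the coordinates of Section~\ref{sec chart}.

(ii) We prove convergence only along subsequences, and do not claim that the limit is unique. Overhanging waves are permitted on $\cm$, but we do not prove that they occur.
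\end{remark}

\subsubsection*{Qualitative theory}

The main step is a compactness theorem for all of $\W$. Put
\[
V=|\nabla\psi|,\qquad y_*=1+\frac{U_0^2}{2\mu},\qquad D=y_*-y,
\]
so that the dynamic boundary condition reads $V^2=2\mu D$. Let $\cl\subset\W$ be the curve of small-amplitude waves from \cite{CWW}; see Theorem~\ref{quote CWW}.

\begin{theorem}[Bounds and compactness]\label{compact}
There is a constant $C$, depending only on the data, such that every wave in $\W$ satisfies
\begin{equation}\label{bounds}
F+a\le C,\qquad |\nabla^k\psi|\le CD^{3/2-k}\quad\text{in }\Ob,\quad k=1,2,3 .
\end{equation}
Every sequence $W_j$ in $\W$ has a subsequence that converges to one of the following:
\begin{enumerate}[label=\rm(\Roman*)]
\item the laminar flow with $\mu=\mucr$, in which case the subsequence eventually lies on $\cl$;
\item a wave in $\W$;
\item an extreme wave with the properties in Theorem~\ref{main}{\rm(d)}.
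\end{enumerate}
\end{theorem}

\begin{corollary}\label{old curve}
The Froude number and amplitude are bounded along the curve of \cite[Theorem~1.1]{CWW}. Every sequence tending to the end of that curve has a subsequence converging to a nonlaminar solitary wave for which $u=c$ at some point.
\end{corollary}

\subsection{History of the problem}

For homogeneous irrotational flow, Amick and Toland \cite{AT} constructed the highest solitary wave. The angle at its crest was determined by Amick, Fraenkel, and Toland \cite{AFT} and by Plotnikov \cite{Plot}. Large solitary waves with vorticity were first obtained by Wheeler \cite{Wheeler}. The theorem of \cite{CWW} added stratification, and it has since been extended to discontinuous vorticity \cite{AW} and to two layers \cite{Sin}. These results end with an approach to horizontal stagnation. The bound on $F$ in \cite[Theorem~4.7]{CWW} degenerates in that limit.

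For constant density, Kozlov \cite{Kozlov} bounded the Froude number of waves with $u<c$ in a different family, in which the vorticity function, flux, and gravity are fixed and the Bernoulli constant varies. His branch ends with unbounded slope, or with an approach to stagnation at the crest or the bed. Haziot and Wheeler \cite{HW} allowed overhanging and internal stagnation for constant vorticity. Their alternatives include unbounded speed and degeneration of a conformal map. Chu, Wang, and Zhang \cite{CWZ} constructed curves that may overhang for a class of analytic vorticity functions. Overhanging waves with an internal stagnation point do exist when gravity is weak \cite{DPMW}.

Limits of periodic rotational waves were studied by Varvaruca \cite{Var}, who assumed a bound on the Bernoulli constant or sign conditions on the vorticity, and who left open whether the limit is laminar. Kozlov and Lokharu \cite{KL} obtained nonlaminar limits for vorticity of one sign, with the possibility that the crest is flat. At a stagnation point on the surface, Varvaruca \cite{Var} and Varvaruca and Weiss \cite{VW2} showed that there is a Stokes corner, a flat point, or a cusp. Flat points have been excluded when the vorticity has a favorable sign near the surface or vanishes there at a suitable rate \cite{Var,VW2,DY}. Related free boundary methods are applied to internal bores in \cite{CWW2}.

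To our knowledge, the existence of an extreme solitary wave on an arbitrary prescribed current is new even for constant density. So is the exclusion of flat crests, which we obtain for limits of monotone waves whatever the vorticity.

\subsection{Plan of the article}

Section~\ref{sec form} introduces the flow force, the flow angle, and local coordinates that permit overturning. Section~\ref{sec lin} treats the linearized problem. The a priori estimates are in Section~\ref{sec qual}. There a momentum balance on the upper part of the wave bounds $F$, and the flow angle supplies two inequalities. The first controls the curvature of the surface. The second, of Hardy type, rules out flat crests and, together with a conjugate flow argument, long plateaus. In Section~\ref{sec limit} we pass to the limit, and in Section~\ref{sec global} we construct $\cm$. The results quoted from elsewhere are stated in the appendix. Results in \cite{CWW} are numbered as in its arXiv version.

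Several tools are borrowed. Elliptic estimates for the flow angle were used for rigidity problems by Hamel and Nadirashvili \cite{HN} and by Gui, Xie, and Xu \cite{GXX}, and are related to the inequality of Sternberg and Zumbrun \cite{SZ}. The gradient bound follows Alt and Caffarelli \cite{AC}, and the monotonicity formula at the crest is that of Varvaruca and Weiss \cite{VW1,VW2}. Identity \eqref{crest id}, Lemma~\ref{conjugate}, and the calculation in Lemma~\ref{critical} come from \cite{CWW}. The continuation argument adapts \cite{Dancer,BT,CWW}.

\section{Formulation}\label{sec form}

From now on, $c$ and $C$ denote positive constants that depend only on the data, unless they concern one fixed wave. The disc with center $z$ and radius $r$ is $\disc_r(z)$. A superscript $+$ on a set denotes its intersection with $\{x>0\}$.

\subsection{The flow angle}

Let $W$ be a regular wave. On $B\cup L$ we have $\psi_x=0$, and hence $\psi_y<0$ by (R3). Since $\Ob$ is simply connected, there is a $C^2$ function $\theta$, vanishing on $B\cup L$, such that
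\[
\nabla\psi=-V\nn,\qquad \nn=(-\sin\theta,\cos\theta),\qquad \tg=(\cos\theta,\sin\theta).
\]
On $S$, the vector $\nn$ is the outward normal and $\tg$ orients $S$ from $x=-\infty$ to $x=+\infty$.

The identities $\dv(V\tg)=0$ and $\dv(V\nn)=-f$ give $\partial_{\tg}V=-V\partial_{\nn}\theta$ and $\partial_{\nn}V=V\partial_{\tg}\theta-f$. Therefore
\begin{equation}\label{hess}
|\nabla^2\psi|^2=|\nabla V|^2+V^2|\nabla\theta|^2\le3V^2|\nabla\theta|^2+2f^2 .
\end{equation}
Moreover, $V^2\nabla\theta=\psi_x\nabla\psi_y-\psi_y\nabla\psi_x$ has divergence $f_y\psi_x$, and $V\partial_{\tg}V=-\mu\sin\theta$ on $S$. Thus
\begin{equation}\label{angle}
-\dv(V^2\nabla\theta)=\mu\rho'(\psi)V\sin\theta\quad\text{in }\Omega,\qquad V^2\partial_{\nn}\theta=\mu\sin\theta\quad\text{on }S .
\end{equation}

If $W\in\W$, then $-\pi<\theta<0$ in $\Omega^+\cup S^+$. Hence $y$ decreases strictly from $1+a$ to $1$ along $S^+$, and
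\[
\Omega=\{0<y\le1\}\cup\{1<y<1+a,\ |x|<X(y)\}
\]
for a positive continuous function $X$, which need not be monotone. The extended function $\psi$ is nonincreasing in $|x|$, so $\psi\ge\mathring\psi$. By (R3) at the crest, $D>0$ in $\Ob$. Since $\mu y\le\mu y_*\le\mucr+U_0^2/2$, the function $f$ is bounded in $C^{1+\alpha}([0,1]\times[0,y_*])$, uniformly in $\mu$.

\subsection{Flow force}

Let $\mathring P(t)=\mu\int_0^t\rho/U$. The pressure
\[
P=\mathring P(\psi)+\tfrac12\big(U(\psi)^2-V^2\big)-\mu\rho(\psi)(y-H(\psi))
\]
vanishes on $S$ and satisfies $P_x=f\psi_x-VV_x$. Consequently the field
\begin{equation}\label{G}
\mathbf G=(P+\psi_y^2,\,-\psi_x\psi_y)
\end{equation}
is divergence free and tangent to $S$ and $B$. Its flux through a vertical line, the \emph{flow force}, is therefore equal to its value at infinity,
\[
\mathscr S=\int_0^1(\mathring P+U^2)\,\frac{dt}{U}\le C .
\]

Consider a vertical segment from bed to surface on which $\psi_x=0$ and $\psi_y<0$, such as $L$. Parametrize it by $t=\psi$ and put $J(t)=y-H(t)$. Then $J(1)=0$ and $J'=1/U-1/V$. The flux of $\mathbf G$ through the segment, minus $\mathscr S$, is
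\[
\int_0^1\Big[\frac{(U-V)^2}{2V}-\mathring PJ'-\frac{\mu\rho J}{V}\Big]dt=\int_0^1\Big[\frac{(U-V)^2}{2V}+\mu\rho JJ'\Big]dt .
\]
When this vanishes, an integration by parts gives the identity of \cite[Lemma~4.6]{CWW}:
\begin{equation}\label{crest id}
\int_0^1\frac{(U-V)^2}{V}\,dt=\mu\Big(J(0)^2+\int_0^1\rho'J^2\,dt\Big).
\end{equation}

\begin{lemma}[Conjugate flows]\label{conjugate}
Let $\Psi(y)$ solve \eqref{problem} in a strip $0<y<k$, with $\Psi'<0$ on $[0,k]$, $\Psi\ge\mathring\psi$, and flow force $\mathscr S$. Then $k=1$ and $\Psi=\mathring\psi$.
\end{lemma}
\begin{proof}
Here $J\ge0$. The equations read $(U^2-V^2)'=2\mu\rho'J$ and $(U^2-V^2)(0)=2\mu J(0)$, so $U\ge V$. Integrating by parts and using \eqref{crest id},
\[
\int_0^1\frac{(U-V)^2(U+V)}{UV}\,dt=-\int_0^1(U^2-V^2)J'\,dt=2\int_0^1\frac{(U-V)^2}{V}\,dt .
\]
Hence $\int_0^1(U-V)^3/(UV)\,dt=0$, which forces $V\equiv U$.
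\end{proof}

\subsection{Function spaces and the operator equation}\label{sec chart}

When streamlines overturn there is no global height function. We use coordinates adapted to a given regular wave $W_0=(\Omega_0,\psi_0,\mu_0)$ instead.

Choose a smooth bounded vector field $N$, symmetric under reflection in $\{x=0\}$, such that $\sup_{\Omega_0}N\cdot\nabla\psi_0<0$ and $N=(0,1)$ for large $|x|$. This can be done by smoothing $\nn$. If $\partial_y\psi_0<0$ everywhere, we take $N\equiv(0,1)$. Let $R=\R\times(0,1)$, and let $Z_0(\xi,t)$ be the point at which $\psi_0=t$ on the integral curve of $N$ through $(\xi,0)$. Then $Z_0\colon\overline R\to\Ob_0$ is a $C^{3+\alpha}$ diffeomorphism, equal to $(\xi,h_0(\xi,t))$ for large $|\xi|$.

We use the spaces of \cite{CWW}, all of whose elements are even in $\xi$:
\[
\X=\{w\in C_{\mathrm b}^{3+\alpha}\cap C^2_0(\overline R):w|_{t=1}=0\},\qquad
\Y=\big(C^{1+\alpha}_{\mathrm b}\cap C_0^0(\overline R)\big)\times\big(C^{2+\alpha}_{\mathrm b}\cap C^1_0(\R)\big).
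\]
Here $C^k_0$ means that the derivatives up to order $k$ vanish at infinity. For small $w\in\X$, the map $Z=Z_0+wN(Z_0)$ is a diffeomorphism onto the closure of a domain $\Omega$. Define $\psi$ on $\Omega$ by $\psi\circ Z=t$, and set
\begin{equation}\label{operator}
\F(w,\mu)=\Big((\Delta\psi-f(\psi,y))\circ Z,\ \big(\tfrac12V^2-\mu D\big)\circ Z\big|_{t=0}\Big).
\end{equation}
The functions $\rho$, $U$, and $H$ are evaluated only at the independent variable $t$. Thus $\F$ is rational in $\mu$, $w$, and the derivatives of $w$, and so it is real analytic from a neighborhood of $(0,\mu_0)$ in $\X\times\R$ into $\Y$. Its zeros are regular waves.

For $Z_0=(\xi,H(t))$ and $N\equiv(0,1)$ we write $\F^0$ for \eqref{operator}. This is the height function operator of \cite{CWW}, with $p=-t$. Whenever $N\equiv(0,1)$, the operator $\F$ is a translate of $\F^0$.

\section{Linearized operators}\label{sec lin}

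\subsection{Fredholm properties}

\begin{lemma}\label{fredholm}
At each of its zeros, $\F_w$ is Fredholm of index $0$. Whether it is invertible depends only on the wave, and not on the choice of $W_0$ or $N$.
\end{lemma}
\begin{proof}
A variation $\dot w$ produces the Eulerian variation $\dot\psi$ given by $\dot\psi\circ Z=-\dot w\,N(Z_0)\cdot\nabla\psi(Z)$. The factor multiplying $\dot w$ is bounded between positive constants. At a solution, $\Delta\psi-f$ vanishes identically and the gradient of $\frac12V^2-\mu D$ is normal to $S$. It follows that
\[
\F_w\dot w=\big(\Delta\dot\psi-f_\psi\dot\psi,\ -V(\partial_{\nn}\dot\psi-\kappa\dot\psi)\big)\circ Z,\qquad
\kappa=V^{-2}\partial_{\nn}\big(\tfrac12V^2-\mu D\big).
\]
So $\F_w$ is uniformly elliptic, with a uniformly oblique boundary condition. By Schauder theory its kernel is isomorphic to the space of even $\dot\psi\in C^{2+\alpha}_{\mathrm b}\cap C^2_0(\Ob)$ that satisfy $\Delta\dot\psi=f_\psi\dot\psi$ in $\Omega$, $\partial_{\nn}\dot\psi=\kappa\dot\psi$ on $S$, and $\dot\psi=0$ on $B$. This space does not depend on the coordinates.

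It remains to compute the index. The operators $T_\sigma=(1-\sigma)\F^0_w(0,\mu)+\sigma\F_w$, $0\le\sigma\le1$, are elliptic and oblique, and their coefficients tend to those of $T_0$ as $|\xi|\to\infty$. For each $\sigma$ there are $\ell$ and $C$ such that
\[
\|\dot w\|_\X\le C\Big(\|T_\sigma\dot w\|_\Y+\sup_{|\xi|\le\ell}|\dot w|\Big).
\]
Otherwise, Schauder estimates and a translation to infinity would give a nonzero bounded solution of $T_0\dot w=0$, contrary to Theorem~\ref{quote CWW}(a). Each $T_\sigma$ is therefore semi-Fredholm, and has the same index as the invertible operator $T_0$.
\end{proof}

We call a regular wave \emph{nondegenerate} if $\F_w$ is invertible there.

\subsection{Nodal properties}

\begin{lemma}[Strict monotonicity]\label{strict}
Let $\psi$ be an even solution of \eqref{problem} in the region between $B$ and a simple symmetric curve $S$. Suppose that $\psi$ and $S$ are $C^3$ away from the crest, and that $V>0$ on $S^+$. If $\psi_x\le0$ and $\psi_x\not\equiv0$ in $\Omega^+$, then $\psi_x<0$ in $\Omega^+\cup S^+$, $\psi_{xx}<0$ in the interior of $L$, and $\psi_{xy}<0$ on $B^+$.
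\end{lemma}
\begin{proof}
We have $\Delta\psi_x=f_\psi\psi_x$ in the connected set $\Omega^+$, and $\psi_x=0$ on $B\cup L$. The strong maximum principle and the Hopf lemma give every claim except the one on $S^+$. If $\psi_x=V\sin\theta$ vanished at a point of $S^+$, then the boundary condition in \eqref{angle} would give $\partial_{\nn}\psi_x=0$ there. This contradicts the Hopf lemma.
\end{proof}

\begin{lemma}[Open property]\label{open}
If $W_0\in\W$, then all zeros of $\F$ near $(0,\mu_0)$ belong to $\W$.
\end{lemma}
\begin{proof}
Let $(w_j,\mu_j)\to(0,\mu_0)$ be zeros of $\F$. Pulled back to $R$, their flow angles $\theta_j$ converge uniformly to $\theta_0$. Since $\inf\theta_0>-\pi$, Lemma~\ref{strict} shows that it suffices to prove $\theta_j\le0$ in $R^+=(0,\infty)\times(0,1)$ for large $j$.

Suppose that this fails along a subsequence. For $\delta>0$ let $\phi_j$ be the positive multiple of $e^{-\delta x}(\theta_j)_+$ with norm $1$ in $H^1(R^+)$. Testing \eqref{angle} with $e^{-2\delta x}(\theta_j)_+$ and using $\theta\sin\theta\le\theta^2$, we find
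\begin{equation}\label{Q}
Q_j(\phi_j):=\int_{\Omega_j^+}\big(V_j^2|\nabla\phi_j|^2-\mu_j\rho'V_j\phi_j^2\big)-\mu_j\int_{S_j^+}\phi_j^2\le C\delta^2 .
\end{equation}
For the laminar flow, the corresponding form in the variables $(\xi,t)$ is
\[
\iint\big(U\phi_\xi^2+U^3\phi_t^2-\mu_0\rho'\phi^2\big)\,d\xi\,dt-\mu_0\int\phi(\xi,0)^2\,d\xi .
\]
By \eqref{mucr}, this is coercive on $H^1$ functions that vanish at $t=1$. Hence there is $\ell$ such that, for large $j$, $Q_j$ is uniformly coercive on such functions supported in $\{\xi\ge\ell\}$.

Since $\theta_0<0$ in $R^+$, the function $\phi_j$ vanishes on any given compact subset of $R^+$ for large $j$. So $\phi_j\rightharpoonup0$ in $H^1$, and $\phi_j$ and its trace tend to zero in $L^2$ on bounded sets. Take smooth functions of $\xi$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1$ has bounded support and $\chi_2$ is supported in $\{\xi\ge\ell\}$. Then
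\[
Q_j(\phi_j)=Q_j(\chi_1\phi_j)+Q_j(\chi_2\phi_j)+o(1)\ge c+o(1),
\]
with $c$ independent of $\delta$. For small $\delta$ this contradicts \eqref{Q}.
\end{proof}

\section{Qualitative properties}\label{sec qual}

In this section $W$ is an arbitrary wave in $\W$.

\subsection{Bounds on the velocity and the Froude number}

\begin{lemma}\label{gradient}
Let $z\in\Omega$, let $z'$ be a nearest point of $S$, and put $d=|z-z'|$. Then $V(z)\le C(V(z')+d)$. Moreover, $V\le C$ in $\Ob$.
\end{lemma}
\begin{proof}
Recall that $0\le\psi\le1$ and $|\Delta\psi|\le C$. If $d\ge1/4$, the gradient estimates in the interior and at the flat bed give $V(z)\le C\le4Cd$.

If $d<1/4$, then $\disc_d(z)\subset\Omega$ because $S\subset\{y>1\}$. Harnack's inequality gives $\psi\ge c\psi(z)-Cd^2$ on $\disc_{d/2}(z)$. Let $r$ be the distance to $z$. For a large constant $C'$, the function $\psi+C'(d^2-r^2)$ is nonnegative and superharmonic in $\disc_d(z)$. In the annulus $d/2<r<d$ it therefore lies above $(c\psi(z)-Cd^2)\log(d/r)/\log2$. Comparing normal derivatives at $z'$ yields $\psi(z)\le Cd(V(z')+d)$. Harnack's inequality and the interior gradient estimate then give $V(z)\le C(\psi(z)/d+d)\le C(V(z')+d)$. Finally, $V\le U_0$ on $S$.
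\end{proof}

\begin{proposition}[Upper bound on $F$]\label{froude}
We have $\mu\ge c$. Consequently $a\le C$, and $D\le C$ and $V\le CD^{1/2}$ in $\Ob$.
\end{proposition}
\begin{proof}
Let $m=\min U^2$. On the crest line, the Cauchy--Schwarz inequality and \eqref{crest id} give
\[
\max J^2\le\int_0^1\frac{(U-V)^2}{V}\,dt\int_0^1\frac{dt}{U^2V}\le\mu\rho(1)\max J^2\cdot\frac{1+a}{m}.
\]
Since $J(0)=a>0$, we conclude that
\begin{equation}\label{fast is tall}
\mu\rho(1)(1+a)\ge m .
\end{equation}

Thus a fast wave is tall. To see that it cannot be, let $1<b<1+a$ and integrate $\dv\mathbf G=0$ over the bounded region $\Omega^+\cap\{y>b\}$. As $\psi_x$ has one sign,
\[
\Big|\int_b^{1+a}(P+V^2)(0,y)\,dy\Big|=\Big|\int_0^{X(b)}(\psi_x\psi_y)(x,b)\,dx\Big|\le\psi(0,b)\sup V\le C .
\]
The integral of $P+V^2$ over all of $L$ is $\mathscr S\le C$. Its integral over $0<y<b$ is therefore at most a constant $C_1$. But $P+V^2\ge m/2-\mu\rho(1)y$, and so
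\begin{equation}\label{balance}
b\,(m-\mu\rho(1)b)\le2C_1\qquad\text{for }1<b<1+a .
\end{equation}
Put $b_0=2+4C_1/m$ and suppose that $\mu\rho(1)b_0\le m/2$. Then the inequality in \eqref{balance} fails at $b=b_0$, so $1+a\le b_0$. This contradicts \eqref{fast is tall}. Hence $\mu>m/(2\rho(1)b_0)$, and $y_*\le C$.

For the last claim, note that $d\le D(z)$ in Lemma~\ref{gradient}. Thus $V(z')^2=2\mu D(z')\le4\mu D(z)$.
\end{proof}

\subsection{Two inequalities for the flow angle}

For $x>0$, let $\eta(x)$ be the height of the highest point of $S$ with abscissa $x$.

\begin{lemma}\label{two}\hfill
\begin{enumerate}[label=\rm(\alph*)]
\item For $z_0\in\Ob$, $D_0=D(z_0)$, and $0<\epsilon\le1/4$,
\begin{equation}\label{small}
\int_{\Omega\cap\disc_{\epsilon D_0}(z_0)}|\nabla^2\psi|^2\le\frac{CD_0}{|\log\epsilon|}.
\end{equation}
\item For every Lipschitz function $\phi$ with compact support in $\Ob\cap\{x>0,\ y>0\}$,
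\begin{equation}\label{hardy}
\mu\int_0^\infty\phi(x,\eta(x))^2\,dx\le\int_\Omega V^2|\nabla\phi|^2 .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Test \eqref{angle} with $\theta\zeta^2$, where $\zeta$ is a cutoff function. Since $|\theta|<\pi$ and $\theta=0$ on $B$,
\[
\int_\Omega V^2|\nabla\theta|^2\zeta^2\le4\pi^2\int_\Omega V^2|\nabla\zeta|^2+2\pi\mu\int_S|\sin\theta|\,\zeta^2+C\int_\Omega\zeta^2 .
\]
Take $\zeta=1$ on $\disc_{\epsilon D_0}(z_0)$, $\zeta=0$ outside $\disc_{\sqrt\epsilon D_0}(z_0)$, and $\zeta$ harmonic in between. Then $\int|\nabla\zeta|^2=4\pi/|\log\epsilon|$, and $V^2\le CD_0$ on the support of $\zeta$. On $S$, the product of $|\sin\theta|$ and the arclength element is $|dy|$. Each horizontal line meets $S$ at most twice, so the boundary term is at most $C\sqrt\epsilon D_0$. Now apply \eqref{hess}.

(b) The function $\vartheta=-\theta$ also solves \eqref{angle}, and $0<\vartheta<\pi$ on the support of $\phi$. Test with $\phi^2/\vartheta$. Since $\rho'\ge0$,
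\[
\mu\int_{S}\frac{\sin\vartheta}{\vartheta}\,\phi^2\le\int_\Omega V^2\nabla\vartheta\cdot\nabla\Big(\frac{\phi^2}{\vartheta}\Big)\le\int_\Omega V^2|\nabla\phi|^2 .
\]
On $(0,\pi)$ we have $\sin\vartheta/\vartheta\ge(\cos\vartheta)_+$. The point $(x,\eta(x))$ is the first point of $S^+$ with abscissa $x$, so $\cos\theta>0$ there for almost every $x$. The area formula now gives \eqref{hardy}.
\end{proof}

\subsection{Nonexistence of flat crests}

\begin{proposition}\label{cone}
We have $D\ge c\min\{|x|,1\}$ in $\Ob$.
\end{proposition}
\begin{proof}
Since $y_*-1\ge U_0^2/(2\mucr)$, only the part of $\Ob$ above $y=1$ matters. It suffices to find $\sigma>0$ and $0<r_0<U_0^2/(2\mucr)$, depending only on the data, for which
\begin{equation}\label{flat}
X(y_1)\ge r,\qquad D(y_1)\le\sigma r,\qquad 0<r\le r_0
\end{equation}
is impossible. Assume \eqref{flat}, so that $\eta\ge y_1$ on $(0,r]$. Let $\beta\in(0,1/2]$ be a constant to be chosen, and take $\sigma\le\beta/8$.

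\emph{Case 1: $X(y_2)<r/2$ for some $y_2<y_1$ with $D(y_2)\le\beta r$.} In this case the wave has a thin overhanging cap. Let $\phi=\min\{(4x/r-2)_+,1\}$ for $y>y_2$ and $\phi=0$ for $y\le y_2$. This function is admissible in \eqref{hardy}, and $\phi(x,\eta(x))=1$ for $3r/4\le x\le r$. Its gradient is at most $4/r$, and is supported in a set of area at most $\beta r^2$ on which $V^2\le C\beta r$. Hence $cr\le C\beta^2r$. We fix $\beta$ so small that this is false.

\emph{Case 2: $X(y)\ge r/2$ for all $y\le y_1$ with $D(y)\le\beta r$.} Put $\ell=\beta r/8$, and let $z\in\Omega$ satisfy $|x|\le4\ell$ and $D(z)\le2\ell$. A nearest point $z'\in S$ has $|x'|\le6\ell<r/2$ and $D(z')\le4\ell<\beta r$. It must therefore lie above $y_1$, and so $V(z')^2\le C\sigma r$. Lemma~\ref{gradient} gives $V(z)^2\le C(\sigma r+r^2)$.

Choose $\phi$ supported in $\{\ell\le x\le4\ell,\ D\le2\ell\}$, equal to $1$ on $\{2\ell\le x\le3\ell,\ D\le\ell\}$, and with $|\nabla\phi|\le C/\ell$. Then \eqref{hardy} yields $c\beta r\le C(\sigma r+r^2)$. This is false if $\sigma$ and $r_0$ are small.
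\end{proof}

\subsection{Uniform regularity}

We first assume a bound on the second derivatives and track the dependence on it.

\begin{lemma}\label{local}
Suppose that $|\nabla^2\psi|\le MD^{-1/2}$ in $\Ob$, where $M\ge1$, and put $\lambda=D/M$. There is $c_0>0$ such that the following hold, with all constants independent of $M$.
\begin{enumerate}[label=\rm(\alph*)]
\item If $z_1,z_2\in S$ and $|z_1-z_2|\le c_0\lambda(z_1)$, then the arc of $S$ between them has length at most $C|z_1-z_2|$.
\item Let $z_0\in\Ob$ and $r=c_0\lambda(z_0)$. On $\Omega\cap\disc_r(z_0)$, the third derivatives of $\psi$ and $r^\alpha$ times their H\"older seminorms are at most $CM^2D(z_0)^{-3/2}$.
\item If moreover $z_0\in S$, then in $\disc_r(z_0)$ the domain is the region on one side of a single graph over the tangent line. This graph has slope at most $1/10$, and it is bounded in $C^{3+\alpha}$ after dilation by $1/r$.
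\end{enumerate}
\end{lemma}
\begin{proof}
The curvature of $S$ is at most $|\nabla^2\psi|/V\le C/\lambda$.

(a) Write $\delta=|z_1-z_2|$, and evaluate $\lambda$ and $D$ at $z_1$. Suppose first that both points lie in $\overline{S^+}$, and let $\ell$ be the length of the arc between them. The height is monotone on this arc, so its curvature is at most $C/\lambda$. If $|\cos\theta|\ge1/2$ throughout the arc, then $\ell\le2\delta$. Otherwise $|\sin\theta|\ge1/2$ on a subarc of length $\min\{\ell,c\lambda\}$, and hence $\min\{\ell,c\lambda\}\le2\delta$. For small $c_0$ this again gives $\ell\le2\delta$.

Now suppose that $x_2<0<x_1$. The horizontal segment from $z_1$ to $(0,y_1)$ lies in $\Ob$ and has length at most $\delta$. For small $c_0$ it follows that $\psi(0,y_1)\le C\delta D^{1/2}$ and $V(0,y_1)\ge cD^{1/2}$. On $L$ we have $\psi_y=-V$. So $\psi_y\le-cD^{1/2}/2$ on $L$ for a distance $c\lambda$ above $y_1$, or until the crest is reached. Since $\psi\ge0$, the crest lies within $C\delta$ of $z_1$, and hence of $z_2$. After decreasing $c_0$, we can apply the first case twice. The remaining cases follow by symmetry.

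(b), (c) Let $z_0\in S$. By (a), $S\cap\disc_r(z_0)$ lies on an arc of length $Cr$, along which the tangent turns by at most $Cc_0$. For small $c_0$ this arc is a graph as in (c). The function
\[
\tilde\psi(\zeta)=\frac{\psi(z_0+r\zeta)}{rD(z_0)^{1/2}}
\]
satisfies $|\nabla\tilde\psi|\le C$, $|\nabla\tilde\psi(0)|\ge c$, and $|\nabla^2\tilde\psi|\le Cc_0$ in the rescaled domain. Rotate so that $\nabla\tilde\psi(0)$ is vertical, and apply the partial hodograph transform \cite{KN}, defining $k$ by $\tilde\psi(\xi,k(\xi,t))=t$. On a rectangle of fixed size, $k$ is bounded in $C^2$, $k_t\ge c$, and
\[
\Big(\frac{1+k_\xi^2}{2k_t^2}\Big)_t-\Big(\frac{k_\xi}{k_t}\Big)_\xi=\tilde f(\xi,t,k),\qquad \frac{1+k_\xi^2}{2k_t^2}=\tilde g(\xi,k)\quad\text{on }t=0 .
\]
Here $\tilde f$ is bounded in $C^{1+\alpha}$, and $\tilde g$ is affine with bounded coefficients. Differentiating in $\xi$, we see that $k_\xi$ solves a uniformly elliptic conormal problem with bounded Lipschitz coefficients. Schauder estimates bound $k_\xi$ in $C^{1+\alpha}$ on a smaller rectangle, and the equation then bounds $k_{tt}$ in $C^\alpha$. One repetition bounds $k$ in $C^{3+\alpha}$. After decreasing $c_0$, this proves (b) and (c) near $S$. At a distance at least $c\lambda$ from $S$, we use the Schauder estimates in the interior or at the bed, on the same scale.
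\end{proof}

\begin{proposition}\label{hessian}
We have $|\nabla^2\psi|\le CD^{-1/2}$ in $\Ob$. Thus Lemma~\ref{local} holds with $M$ depending only on the data.
\end{proposition}
\begin{proof}
The number $M=\sup D^{1/2}|\nabla^2\psi|$ is finite, and we may assume that $M\ge4$. Choose $z_0$ with $|\nabla^2\psi(z_0)|\ge\frac12MD_0^{-1/2}$, where $D_0=D(z_0)$. By Lemma~\ref{local}, $|\nabla^2\psi|\ge\frac14MD_0^{-1/2}$ on a subset of $\Omega\cap\disc_{D_0/M}(z_0)$ of area at least $c(D_0/M)^2$. Taking $\epsilon=1/M$ in \eqref{small} gives $cD_0\le CD_0/\log M$.
\end{proof}

This completes the proof of \eqref{bounds}. By the Arzel\`a--Ascoli theorem, any sequence of horizontal translates of waves in $\W$ now has a subsequence with a \emph{local limit}. By this we mean that $\mu_j\to\mu>0$, that $\psi_j$ converges locally uniformly, and that in $\{y<y_*\}$ the surfaces and stream functions converge locally in $C^3$. In that region the limit is a $C^{3+\alpha}$ solution of \eqref{problem}. Its surface is a properly embedded curve, which could a priori be disconnected.

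\subsection{Uniform decay and supercriticality}

\begin{proposition}[Nonexistence of plateaus]\label{decay}
There is $\ell_0$ such that every wave in $\W$ has $\psi_y\le-c$ for $|x|\ge\ell_0$, and its streamlines there are graphs $y=h(x,t)$. Moreover, $h-H$ and its derivatives up to order three tend to zero as $|x|\to\infty$, uniformly over $\W$.
\end{proposition}
\begin{proof}
It suffices to show that if $W_j\in\W$ and $x_j\to\infty$, then every local limit of $\psi_j(\,\cdot+x_j,\cdot\,)$ is $\mathring\psi$ on the strip $0<y<1$. By Proposition~\ref{cone}, such limits lie in $\{D\ge c\}$.

\emph{Step 1.} Suppose that the limit is a function $\Psi(y)$. Its gradient does not vanish on the limiting surface, which therefore consists of finitely many horizontal lines. Let $k_1<y<k$ be the highest strip of fluid, so that $\Psi'(k)<0$.

Apply \eqref{hardy} with $\phi=\chi((x-x_j)/\ell)\,\omega(y)$, where $\chi$ is a bump function and $\omega$ is Lipschitz and vanishes below some $y_1\in(k_1,k)$. Letting $j\to\infty$ and then $\ell\to\infty$, we obtain
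\[
\mu\,\omega(k)^2\le\int_{y_1}^k\Psi'^2\omega'^2\,dy .
\]
If $\Psi'\neq0$ on $[y_1,k]$, the choice $\omega'=1/\Psi'^2$ gives $\mu\int_{y_1}^k\Psi'^{-2}\,dy\le1$. Since $\Psi'$ is Lipschitz, this integral would diverge as $y_1$ decreased to a zero of $\Psi'$. Hence $\Psi'<0$ on $[k_1,k]$. In particular $\Psi(k_1)>0$, so the lower boundary of the strip is the bed. The inequality $\Psi\ge\mathring\psi$ and the value of the flow force pass to the limit. By Lemma~\ref{conjugate}, $k=1$ and $\Psi=\mathring\psi$.

\emph{Step 2.} Monotonicity gives $\iint_{\{x>0\}}|\partial_x\psi_j|\,dx\,dy\le y_*\le C$. So there are $\xi_j\in[x_j/4,x_j/2]$ for which the integral of $|\partial_x\psi_j|$ over $\{|x-\xi_j|\le\sqrt{x_j}\}$ tends to zero. Every local limit along $\xi_j$ is independent of $x$, and so equals $\mathring\psi$ by Step~1. For $|x|\le x_j/2$ we have
\[
\mathring\psi(y)\le\psi_j(x+x_j,y)\le\psi_j(\xi_j,y).
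\]
Thus every local limit along $x_j$ has stream function $\mathring\psi$ as well, and Step~1 identifies its domain.
\end{proof}

The next lemma concerns only the tail of a wave, so it is not affected by overturning or stagnation elsewhere.

\begin{lemma}[Nonexistence of critical waves]\label{critical}
No solution of \eqref{problem} with $\mu=\mucr$ satisfies {\rm(R2)} and has $\psi_x<0$ in $\Omega$ for all large $x$.
\end{lemma}
\begin{proof}
A nonnegative minimizer $\Phi$ in \eqref{mucr} satisfies $(U^3\Phi')'+\mucr\rho'\Phi=0$, with $\Phi(1)=0$ and $U^3\Phi'+\mucr\Phi=0$ at $t=0$. It follows that $\Phi'<0$ on $[0,1]$.

For large $x$, regard $\nu=\psi_x$, $b=-\psi_y$, and $J=h-H$ as functions of $(x,t)$. Then $J_t=1/U-1/b$, and \eqref{problem} becomes
\[
\nu_x=\tfrac12(U^2-V^2)_t-\mucr\rho'J,\qquad U^2-V^2=2\mucr J\quad\text{at }t=0 .
\]
Multiply by $\Phi$ and integrate by parts. The boundary terms cancel, leaving
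\[
\frac{d}{dx}\int_0^1\nu\Phi\,dt=\int_0^1\Big[\frac{V^2-U^2}{2}-U^3J_t\Big]\Phi'\,dt
=\int_0^1\Big[\frac{\nu^2}{2}+\frac{(b-U)^2(b+2U)}{2b}\Big]\Phi'\,dt\le0 .
\]
So $\int_0^1\nu\Phi\,dt$ is negative and nonincreasing. By (R2) it tends to zero, which is impossible.
\end{proof}

\section{Limiting waves}\label{sec limit}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{compact}]
The bounds \eqref{bounds} have been proved. Let $W_j\in\W$, and pass to a local limit $(\Omega,\psi,\mu)$ with $a_j\to a$. By Proposition~\ref{decay}, the convergence is uniform in $C^3$ for $|x|\ge\ell_0$, and the limit satisfies (R2).

For small $\delta$, Proposition~\ref{cone} confines $S_j\cap\{\delta/2\le D\le\delta\}$ to a box of size $C\delta$. Covering it by a bounded number of the discs in Lemma~\ref{local}(c), we see that its length is at most $C\delta$. Summing dyadically, $S_j\cap\{D\le\delta\}$ has length at most $C\delta$. In the same way, $S_j\cap\{|x|\le\ell_0\}$ has length at most $C$.

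Let $\gamma_j(\sigma)$, $\sigma\ge0$, parametrize $\overline{S_j^+}$ by arclength from the crest. Since $D$ increases along $\gamma_j$, we have $D(\gamma_j(\sigma))\ge c\min\{\sigma,1\}$. Along a subsequence, $\gamma_j$ therefore converges locally uniformly to a curve $\gamma$ which is regular and $C^{3+\alpha}$ for $\sigma>0$. By Lemma~\ref{local}(a), $\gamma$ and its mirror image form a simple curve $S$, and $\Omega$ is the region between $B$ and $S$. If $1+a<y_*$, then $S$ and $\psi$ are $C^{3+\alpha}$ at the crest too. Thus $W_j$ converges in the sense of the introduction.

The limit inherits \eqref{bounds}, Proposition~\ref{cone}, and Lemma~\ref{local} away from the point $(0,y_*)$. These give $\psi\in C^{1+1/2}(\Ob)$: for two points closer together than $cD$ use the bound on $\nabla^2\psi$, and otherwise use $V\le CD^{1/2}$. Also $\psi_x\le0$ in $\Omega^+$, $\psi_y\le0$ on $L$, and $V>0$ on $S^+$.

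Suppose first that $\psi_x\equiv0$. Then $S$ is horizontal and the limit is the laminar flow. For large $j$, the wave $W_j$ has a global height function $h_j$. The difference $w_j=h_j-H$ is bounded in $\X$ and tends to zero in $C^3$. It solves the linear problem $\big(\int_0^1\F^0_w(\sigma w_j,\mu_j)\,d\sigma\big)w_j=0$, so Schauder estimates give $w_j\to0$ in $\X$. If $\mu<\mucr$, then Theorem~\ref{quote CWW}(a) and the implicit function theorem would force $w_j=0$. Hence $\mu=\mucr$, and $W_j\in\cl$ for large $j$ by Theorem~\ref{quote CWW}(b). This is case (I).

Otherwise the limit is monotone by Lemma~\ref{strict}, and supercritical by Lemma~\ref{critical}. Lemma~\ref{strict} also shows that $\psi_y<\psi_y(0,0)\le0$ on $B^+$, so every stagnation point lies on $L$. If there are none, we are in case (II). If there is one, the limit is an extreme wave. It is of type (ii) when $1+a<y_*$. When $1+a=y_*$, it is of type (i) by Proposition~\ref{stokes} below.
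\end{proof}

\subsection{The Stokes corner}

\begin{proposition}\label{stokes}
Suppose that the limit above has $1+a=y_*$. Let $r$ be the distance to the crest and $\varphi$ the angle from the downward vertical. Then the crest is an isolated stagnation point,
\[
\psi=\tfrac23\sqrt\mu\;r^{3/2}\cos\tfrac{3\varphi}2+o(r^{3/2})\qquad\text{in }\Omega,
\]
and $\theta\to-\pi/6$ as the crest is approached along $S^+$.
\end{proposition}
\begin{proof}
Move the origin to the crest, so that $D=-y$. Write $\Omega_r=\Omega\cap\disc_r(0)$ and $\Gamma_r=\Omega\cap\partial\disc_r(0)$. We have $V\le Cr^{1/2}$ and $\psi\le Cr^{3/2}$. The field $(V^2+2\mu D)z-2(z\cdot\nabla\psi)\nabla\psi$ is tangent to $S$ and has divergence $6\mu D-2f\,z\cdot\nabla\psi$. Applying the divergence theorem to it and to $\psi\nabla\psi$, we obtain for almost every small $r$
\[
r\int_{\Gamma_r}(V^2+2\mu D-2\psi_r^2)=6\mu\int_{\Omega_r}D+O(r^{7/2}),\qquad
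\int_{\Omega_r}V^2=\int_{\Gamma_r}\psi\psi_r+O(r^{7/2}).
\]
Hence the bounded, locally absolutely continuous function
\[
\mathcal E(r)=r^{-3}\int_{\Omega_r}(V^2+2\mu D)-\tfrac32r^{-4}\int_{\Gamma_r}\psi^2
\]
satisfies
\[
\mathcal E'(r)=2r^{-3}\int_{\Gamma_r}\Big(\psi_r-\frac{3\psi}{2r}\Big)^2+O(r^{-1/2}).
\]
Integrating in $r$ shows that
\begin{equation}\label{weiss}
\int_{\Omega_r}|z|^{-5}\big(z\cdot\nabla\psi-\tfrac32\psi\big)^2\longrightarrow0\qquad\text{as }r\to0 .
\end{equation}

The estimates in \eqref{bounds}, Proposition~\ref{cone}, and Lemma~\ref{local} are preserved by the dilation $\psi\mapsto r^{-3/2}\psi(r\,\cdot\,)$. Along a subsequence of any sequence $r\to0$, the dilated surfaces and stream functions therefore converge in $C^3$ locally away from the origin. The limiting domain $\Omega^0$ lies in a cone $\{D\ge c|x|\}$. Its surface $S^0$ is nonempty, because $S$ meets every line $\{D=r\}$ with $r$ small. The limit $\psi^0\ge0$ is harmonic in $\Omega^0$, with $\psi^0=0$ and $|\nabla\psi^0|^2=2\mu D>0$ on $S^0$.

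The integral in \eqref{weiss} is scale invariant, so $z\cdot\nabla\psi^0=\frac32\psi^0$. In particular, $S^0$ is everywhere tangent to the radial direction and is a union of rays. The horizontal sections of $\Omega^0$ are symmetric intervals, like those of $\Omega$. So $\Omega^0$ is a single sector, symmetric about the downward vertical.

A nonzero, nonnegative harmonic function of degree $3/2$ can vanish on both sides of a sector only if the opening is $2\pi/3$. It then equals $Ar^{3/2}\cos(3\varphi/2)$, and the boundary condition gives $A=\frac23\sqrt\mu$. The limit is thus unique, and the whole family of dilations converges. The assertions follow from this $C^1$ convergence and the fact that $|\nabla\psi^0|^2=\mu r$.
\end{proof}

\section{Large-amplitude existence theory}\label{sec global}

\subsection{Global continuation}

\begin{lemma}\label{chart}
Let $W_0\in\W$. The map that sends a zero of \eqref{operator} to its wave is a homeomorphism from a neighborhood of $(0,\mu_0)$ in $\F^{-1}(0)$ onto a neighborhood of $W_0$ in $\W$.
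\end{lemma}
\begin{proof}
The map is continuous, and it takes values in $\W$ by Lemma~\ref{open}. By Theorem~\ref{compact}, convergence in the metric of $\W$ implies uniform $C^3$ convergence of the surfaces and stream functions. The $C^{3+\alpha}$ norms stay bounded by Lemma~\ref{local}.

For $W$ near $W_0$, extend $\psi$ across $S$ with bounded $C^{3+\alpha}$ norm. By the implicit function theorem, the equation $\psi(Z_0+wN(Z_0))=t$ has a unique small solution $w(\xi,t)$. It lies in a bounded subset of $\X$, depends continuously on $W$ in $C^3$, and satisfies $\F(w,\mu)=0$. The difference of two such zeros solves a linear elliptic problem with uniformly controlled coefficients. Schauder estimates give
\[
\|w-\tilde w\|_\X\le C\big(\sup|w-\tilde w|+|\mu-\tilde\mu|\big),
\]
so the inverse map is continuous into $\X\times\R$.
\end{proof}

Let $\mathcal A\subset\W$ be the set of nondegenerate waves. By Lemmas~\ref{fredholm} and~\ref{chart} and the implicit function theorem, each component of $\mathcal A$ is a curve parametrized by $\mu$ in an open interval. We call these components \emph{arcs}. The points of $\overline{\mathcal A}\setminus\mathcal A$, with the closure taken in $\W$, are called \emph{vertices}.

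At each vertex we fix, once and for all, one coordinate system \eqref{operator} centered there. By Theorem~\ref{quote BT}, near the vertex $\overline{\mathcal A}$ consists of finitely many analytic curves through it. This groups the ends of arcs at the vertex into disjoint pairs. No compatibility between the analytic structures at different vertices will be needed.

\begin{proposition}\label{curve}
There is a continuous curve $\cm=\{W(s):0<s<\infty\}\subset\W$ that begins with $\cl$, never returns to it, and has no limit point in $\W$ as $s\to\infty$.
\end{proposition}
\begin{proof}
Let $A_0$ be the arc containing $\cl$, oriented by decreasing $\mu$. Its initial end tends to the laminar flow, and so is not at a vertex. If the oriented arc $A_k$ terminates at a vertex, let $A_{k+1}$ be the oriented arc that starts with the paired end. If it does not, stop. Concatenating these arcs and vertices gives $\cm$.

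No arc is used twice. Indeed, each oriented arc has at most one predecessor and $A_0$ has none, so no arc recurs with the same orientation. Suppose that $A_l$ were the reverse of $A_k$ for some $l>k$. By the symmetry of the pairing, $A_{l-1}$ would be the reverse of $A_{k+1}$, and so on. We would arrive at an arc equal to its own reverse or an end paired with itself, both of which are impossible. In particular, $\cm$ does not return to $\cl$.

Suppose that $W(s_j)\to W_*\in\W$ for some $s_j\to\infty$. Then $W_*\in\overline{\mathcal A}$, so a neighborhood of $W_*$ meets $\overline{\mathcal A}\setminus\{W_*\}$ in finitely many half-branches tending to $W_*$, each contained in an arc. Hence $\cm$ has only finitely many arcs. Since $\mu$ is strictly monotone on the last of them, its terminal part is one of these half-branches, and it terminates at $W_*$. If $W_*\in\mathcal A$, this contradicts the maximality of the arc. If $W_*$ is a vertex, the construction would not have stopped.
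\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\cm$ be the curve in Proposition~\ref{curve}. Part (a) follows from Theorem~\ref{quote CWW}(b), and part (b) from \eqref{bounds}. Given $s_j\to\infty$, apply Theorem~\ref{compact} to $W(s_j)$. Proposition~\ref{curve} excludes (I) and (II), so a subsequence converges to an extreme wave with the properties in (d).

If this wave stagnates at the crest, then $V_j^2=2\mu_jD\to0$ at the crest of $W(s_j)$. Otherwise the convergence is $C^1$ everywhere. In both cases $\min_{\{x=0\}}V_j\to0$ along the subsequence. Since $s_j$ was arbitrary, (c) follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{old curve}]
By \cite[Theorem~1.1 and Lemma~6.6]{CWW}, the curve in question lies in $\W$, and $\inf|\psi_y|\to0$ along it. So Theorem~\ref{compact} applies, and case (I) cannot occur. Points at which $\partial_y\psi_j\to0$ stay bounded by Proposition~\ref{decay}. At any accumulation point, the limit has $\psi_y=0$.
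\end{proof}

\subsection{Location of the stagnation point}

Consider a wave in $\W$ or a limiting extreme wave. On a segment of $L$ where $V>0$, use $t=\psi$ as the variable. There $(V^2)'=2\psi_{yy}=2(f-\psi_{xx})$, so Lemma~\ref{strict} gives
\begin{equation}\label{ode}
(U^2-V^2)'<2\mu\rho'J,\qquad J'=\frac1U-\frac1V .
\end{equation}
At the crest, $J=a$ and $U^2-V^2=2\mu a\in(0,U_0^2]$.

\begin{proof}[Proof of Theorem~\ref{location}]
(a) Suppose that a limit has a stagnation point below the crest. By Theorem~\ref{main}(d) there is a highest one. Let $t_2>0$ be the value of $\psi$ there, so that $V>0$ on $(0,t_2)$ and $V(t_2)=0$.

If $V<U$ on $(0,t_2)$, then $J\le a$ there. Integrating \eqref{ode} gives
\[
U(t_2)^2<2\mu a\,\rho(t_2)\le U_0^2\rho(t_2).
\]
Otherwise, let $t_1$ be the last point of $(0,t_2)$ at which $V=U$. Integrate \eqref{ode} from $t_1$ to $t_2$, using $2\mu J\le2\mu y_*\le U_0^2+2\mucr$ and the second condition in \eqref{criterion}. This gives
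\[
U(t_2)^2<(U_0^2+2\mucr)(\rho(t_2)-1)\le U_0^2\rho(t_2).
\]
Either way we contradict the first condition in \eqref{criterion}.

For a fluid at rest at infinity, $U^2=\rho U_0^2$. Using $H$ as a trial function in \eqref{mucr} gives $\mucr\le\int_0^1U\,dt=\int_0^1U(\mathring\psi)^2\,dy\le\rho(1)U_0^2$. So \eqref{criterion} holds when $2\rho(1)(\rho(1)-1)\le1$, and in particular when $\rho(1)\le4/3$, as claimed in the introduction.

(b) Take $\rho\equiv1$ and $\mathring\psi(y)=1-\epsilon y-(1-\epsilon)y^2$, with $\epsilon>0$ small. Then $f\equiv-2(1-\epsilon)$, and
\[
U(t)^2=\epsilon^2+4(1-\epsilon)(1-t),\qquad \mucr=\Big(\int_0^1U^{-3}\,dt\Big)^{-1}=\epsilon(2-\epsilon).
\]
We claim that no wave in $\W$ has $a=1$. Suppose that one does. The function $g=\psi-\mathring\psi\ge0$ is harmonic in $0<y<1$ and vanishes on $B$, and $g_y(0,0)=\epsilon-V(0,0)<\epsilon$. Harnack's inequality and the barrier used in Lemma~\ref{gradient}, applied in the disc of radius $1/2$ about $(0,1/2)$, give $g(0,1/2)\le K\epsilon$ for an absolute constant $K$. Thus $\psi(0,1/2)\le3/4+K\epsilon$. By \eqref{ode}, $V^2\ge U^2-2\mu a\ge U^2-4\epsilon$ on $L$. The part of $L$ above $y=1/2$ has length $3/2$, and so
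\[
\frac32\le\int_0^{3/4+K\epsilon}\frac{dt}{\sqrt{U^2-4\epsilon}} .
\]
The right-hand side tends to $1/2$ as $\epsilon\to0$, which proves the claim for small $\epsilon$.

The amplitude is continuous on $\cm$ and tends to zero as $s\to0$. Hence $a<1$ along the whole curve. At the crest of any limit we therefore have $V^2\ge(2-\epsilon)^2-4\epsilon>0$, so the limit is of type (ii).
\end{proof}

\appendix

\section{Quoted results}

Apart from standard linear elliptic theory \cite{GT}, the proofs of Theorems~\ref{main}, \ref{location}, and~\ref{compact} use the following two results. The first collects Lemmas~3.6, 3.7, and~6.6 and Theorem~5.1 of \cite{CWW}, in our notation. The Euler--Lagrange equation of \eqref{mucr} is the Sturm--Liouville problem of \cite[Lemma~3.1]{CWW}, so the two definitions of $\mucr$ agree.

\begin{theorem}[Chen, Walsh, and Wheeler]\label{quote CWW}\hfill
\begin{enumerate}[label=\rm(\alph*)]
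\item For $0<\mu<\mucr$, the operator $\F^0_w(0,\mu)\colon\X\to\Y$ is invertible. It is also injective on the space of all $\dot w\in C^{3+\alpha}_{\mathrm b}(\overline R)$ that vanish at $t=1$.
\item There is a continuous curve $\cl=\{(w^\epsilon,\mucr-\epsilon):0<\epsilon<\epsilon_*\}$ of zeros of $\F^0$, with $\|w^\epsilon\|_\X\to0$ as $\epsilon\to0$. Along it $\F^0_w$ is invertible, and $w^\epsilon_\xi<0$ for $\xi>0$ and $0\le t<1$. Every zero of $\F^0$ for which $w(\,\cdot\,,0)>0$, and for which $\|w\|_\X$ and $\mucr-\mu>0$ are sufficiently small, lies on $\cl$.
\end{enumerate}
\end{theorem}

The second is the local step in analytic global bifurcation theory. See \cite{Dancer}, and \cite[Chapter~7 and the proof of Theorem~9.1.1]{BT}.

\begin{theorem}[Dancer; Buffoni and Toland]\label{quote BT}
Let $\F$ be a real-analytic map from an open subset of $\X\times\R$ into $\Y$, and let $\mathcal A$ be the set of its zeros at which $\F_w$ is invertible. Suppose that $z_0\in\overline{\mathcal A}\setminus\mathcal A$ lies in the domain of $\F$, and that $\F_w(z_0)$ is Fredholm of index $0$. Then, in some neighborhood of $z_0$, the set $\overline{\mathcal A}$ is the union of finitely many injective real-analytic curves $(-1,1)\to\X\times\R$. These curves pass through $z_0$ at the parameter value $0$. Apart from $z_0$, they are disjoint and lie in $\mathcal A$.
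\end{theorem}

\end{document}
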